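\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hG}{\widehat{G}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
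\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}

\title{Smoothing canonical threefold singularities of multiplicity at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an isolated canonical Gorenstein singularity of dimension three. In multiplicity at most five, $X$ is smoothable by the structure theorems in low codimension, whereas from multiplicity six onward its deformations can be obstructed. We prove that $X$ is smoothable whenever its multiplicity is at most seven. This bound is sharp. As a consequence, a $\QQ$-factorial Calabi-Yau threefold with isolated singularities of multiplicity at most seven is smoothable. In this range, the local hypotheses in the smoothing theorems of Gross, Namikawa and Imagi can therefore be removed.
\end{abstract}

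\maketitle

\section{Introduction}

Let $X$ be the germ of an isolated singularity, and let $\Def(X)$ be the base of its semiuniversal deformation. The germ $X$ is \textsl{smoothable} if there are smooth fibers arbitrarily close to it. Complete intersections are smoothable and have smooth base spaces. The same is true of three-dimensional Gorenstein singularities of codimension three, which are defined by Pfaffians \cite[6.3]{Wahl81}. For a canonical Gorenstein threefold singularity, these results cover the multiplicities $m\le 5$.

For larger $m$, the basic examples are the anticanonical cones over del Pezzo surfaces of degree $m$ \cite{Altmann}. For $m=6$ the base space is reducible, and for $m=7$ it is not reduced, but both cones are smoothable. The cone over $\mathbb{F}_1$, which has $m=8$, is not smoothable. A general canonical singularity is far from being such a cone. Its projectivized tangent cone can be reducible, nowhere reduced, or itself a cone, and it can have arbitrarily many crepant divisors.

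One reason to study these singularities is that they arise in the following way.

\begin{definition}
A \textsl{Calabi-Yau threefold} is a projective threefold $Y$ with canonical singularities such that $\omega_Y\cong\cO_Y$ and $H^1(Y;\cO_Y)=0$.
\end{definition}

Contracting a smooth Calabi-Yau threefold and smoothing the result is the standard way to pass from one family to another. The fundamental smoothing theorem is due to Namikawa and Steenbrink \cite[Theorem 2.4]{NS}:

\begin{theorem}\label{thmNS}
A $\QQ$-factorial Calabi-Yau threefold with isolated hypersurface singularities is smoothable.
\end{theorem}

With isolated local complete intersection (lci) singularities, $\Def(Y)$ is smooth \cite{Nam94}; see \cite{Friedman} for higher dimensions. For other singularities it need not be, and Gross proved the following \cite[Theorems 4.3 and 5.8]{Gross}:

\begin{theorem}\label{thmG}
Let $Y$ be a $\QQ$-factorial Calabi-Yau threefold with a projective crepant resolution $\pi\colon\hY\to Y$. If all singular points of $Y$ are good, then $Y$ is smoothable. If $\pi$ is a primitive contraction of a divisor to a point, then $Y$ is smoothable unless this divisor is $\PP^2$ or $\mathbb{F}_1$.
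\end{theorem}

Among other things, being \textsl{good} requires that the blowup of the point have isolated singularities and an irreducible exceptional divisor. Gross calls this hypothesis artificial and raises the problem of weakening his assumptions. Namikawa replaced it by the hypothesis that each singular point is smoothable and has a smooth base space \cite[Theorem 5]{Nam97}. The most general statement to date is in a preprint of Imagi \cite[Corollary 1.10]{Imagi}, which in our setting reads:

\begin{theorem}\label{thmI}
Let $Y$ be a $\QQ$-factorial Calabi-Yau threefold with isolated singularities. Suppose that, for every singular point $x$, the smooth fibers are dense in $\Def(Y,x)$. Then the smooth fibers are dense in $\Def(Y)$.
\end{theorem}

These theorems do not say which singularities satisfy their hypotheses, and they are hard to apply when the equations are unknown. We determine the exact range of multiplicities in which local smoothability is automatic.

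\begin{theorem}\label{local}
Let $X$ be an isolated canonical Gorenstein threefold singularity of multiplicity at most $7$, or equivalently of embedding dimension at most $8$. Then $X$ is smoothable, and the smooth fibers are dense in $\Def(X)$.
\end{theorem}

\begin{theorem}\label{global}
Let $Y$ be a $\QQ$-factorial Calabi-Yau threefold whose singularities are isolated and have multiplicity at most $7$. Then $Y$ is smoothable, and the smooth fibers are dense in $\Def(Y)$.
\end{theorem}

The main case is $m=7$. The proof of Theorem~\ref{local} rests on two observations.
\begin{enumerate}
\item Write $X$ as a finite cover of $\CC^3$, that is, as a map to a space $\cU$ of algebras of length $m$. Although $\cU$ is singular, the product on $\Tor$ provides globally defined vector fields on it, and the deformations which they induce extend over every base. For $m\le 7$ these fields suffice to remove all terms of higher order. In this way $X$ is replaced by a one-parameter family of projective surfaces of degree $m$.
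\item The general surface in this family may be singular, and even nonreduced. However, its Hilbert scheme is smooth of the expected dimension, and a dimension count shows that it is a limit of smooth del Pezzo surfaces. The smoothing of the cone over a smooth del Pezzo surface can then be specialized to a deformation of $X$ which lowers the multiplicity.
\end{enumerate}

\begin{remark}
(i) The cone over $\mathbb{F}_1$ shows that Theorem~\ref{local} is sharp. It occurs as the only singularity of a Calabi-Yau threefold \cite{Wuebben}, but we do not claim a $\QQ$-factorial example. Theorem~\ref{global} fails in multiplicity $9$, for the quotient of the cube of the Fermat cubic curve by $\boldsymbol{\mu}_3$. Without $\QQ$-factoriality it already fails for nodes \cite{Fri86}.

\smallskip\noindent
(ii) We do not decide whether a $\QQ$-factorial Calabi-Yau threefold with smoothable isolated singularities of arbitrary multiplicity is smoothable.

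\smallskip\noindent
(iii) Spaces like $\cU$ are studied in \cite{CN}, \cite{RS} and \cite{JRS}. Our vector fields are a universal form of the unobstructed deformations which arise from linkage, an idea due to Buchweitz \cite{Buchweitz}. Explicit equations for base spaces of the related curve and surface singularities are given in \cite{Stevens}, \cite{LP} and \cite{Stevens25}; we will not need them.
\end{remark}

Sections~\ref{algebra} and \ref{geometry} carry out steps (1) and (2). Theorem~\ref{local} is proved in \S\ref{localproof}. Together with Theorem~\ref{thmI}, it implies Theorem~\ref{global}. So as not to depend on \cite{Imagi}, we prove Theorem~\ref{thmI} in \S\ref{globalproof} by a dimension count modeled on \cite[\S4]{Gross}.

\subsection*{Notation and conventions}
We work over $\CC$. A finite scheme is \textsl{curvilinear} if it has embedding dimension at most $1$ at each point. The normal sheaf of a subscheme $V$ of projective space is $N_V$. For a variety $Y$, the tangent sheaf is $T^0_Y$, the sheaf of first order deformations is $T^1_Y$, and the tangent space to $\Def(Y)$ is $\mathbb{T}^1_Y$. References to \cite{Gross} follow the published numbering.

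\section{Results from commutative algebra}\label{algebra}

In this section and the next, $X$ is an isolated canonical Gorenstein threefold singularity of multiplicity $m\in\{6,7\}$, and $n=m-2$.

\subsection{The tangent cone}
We recall some results of Reid \cite{Reid80}, Laufer \cite{Laufer77} and Sally \cite{Sally}, valid for all $m\ge3$; see also \cite[\S\S4.4, 5.3]{KM98}.

\begin{theorem}\label{structure}
The germ $X$ has embedding dimension $m+1$, and a general hyperplane section $S=\{\ell=0\}$ is minimally elliptic. Let $Z$ be the fundamental cycle on the minimal resolution $\widetilde S$, and let $L=\cO_Z(-Z)$.
\begin{enumerate}
\item[\rm(i)] $K_{\widetilde S}\equiv-Z$, $Z^2=-m$, and $\chi(\cO_D)\ge1$ for every cycle $0<D<Z$.
\item[\rm(ii)] $L$ is base point free, $H^1(Z;L^j)=0$ for $j\ge1$, and $\operatorname{gr}\cO_S=\bigoplus_{j\ge0}H^0(Z;L^j)$. This ring is Gorenstein, with $h$-vector $(1,n,1)$.
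\item[\rm(iii)] The blowup of $S$ at its singular point has only rational double points.
\end{enumerate}
\end{theorem}

By (iii), the curve $\Gamma_0=\operatorname{Proj}\operatorname{gr}\cO_S\subseteq\PP^{n+1}$ is lci and its general hyperplane section is curvilinear. It need not be reduced.

Let $R=\mathbb{S}/I$ be any graded Gorenstein ring with $h$-vector $(1,n,1)$, where $\mathbb{S}=\operatorname{Sym}R_1$. The minimal resolution of $I(2)$ has the form
\begin{equation}\label{res}
0\to\mathbb{S}(-n)\to V_{n-2}\otimes\mathbb{S}(2-n)\to\cdots\to V_1\otimes\mathbb{S}(-1)\to V_0\otimes\mathbb{S}.
\end{equation}
Since the dual of the minimal resolution of $R$ is again a minimal resolution,
\begin{equation}\label{inj}
V_i^*\to V_{i+1}^*\otimes R_1\quad\text{is injective for }0\le i\le n-3.
\end{equation}

\subsection{A space of Gorenstein algebras}
Consider the quotients of $\CC[x_1,\dots,x_n]$ with basis $1,x_1,\dots,x_n,x_1^2$. Let $\lambda$ be the coefficient of $x_1^2$ in this basis. Let $\cU=\Spec O$ be the affine open subscheme of $\operatorname{Hilb}^m(\Aff^n)$ consisting of those quotients for which the matrix $q=(\lambda(x_ix_j))$ is invertible. Write $A=O[x]/I$ for the universal algebra. The pairing $\lambda(ab)$ is perfect, so $A$ is Gorenstein over $O$. Vector fields on $\cU$ are the same as elements of $\Hom_A(I/I^2,A)$.

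Scaling the $x_i$ grades $O$, and the structure constants of $A$ have weights between $0$ and $4$. The fixed locus $\cU_0$ is the smooth variety of invertible symmetric matrices $q$ with $q_{11}=1$. Its points are graded algebras $A_q$ with Hilbert function $(1,n,1)$. Let $\Sigma\cong\Aff^n\times\cU_0$ be the set of their translates. A local Gorenstein algebra of embedding dimension $n$ has length at least $n+2$, with equality only for this Hilbert function. Hence \emph{the algebras outside $\Sigma$ have embedding dimension at most $n-1$ at every point}.

Taking the center of mass gives $\cU=\Aff^n\times\cC$, where $\cC$ is defined by $\operatorname{tr}(x_i)=0$.

\begin{lemma}\label{linear}
There is an equivariant closed embedding $\cC\subseteq\cU_0\times W$, where $W$ is a vector space of weight one. It identifies $\cU_0$ with $\cU_0\times\{0\}$.
\end{lemma}
\begin{proof}
Write $A_q=\CC[x]/I_q$. By \eqref{inj} with $i=0$, the tangent space $\Hom(I_q,A_q)$ vanishes in degrees $\le-2$. By the graded Nakayama lemma, $O$ is generated over $O_0$ by $O_1$.
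\end{proof}

We write points of $\cU$ as $(b,q,c)$, where $b\in\Aff^n$ and $c$ lies in the cone $\cC_q\subseteq W$. Thus $\Sigma=\{c=0\}$. Let $\cU^\circ$ be the smooth locus of $\cU-\Sigma$. It contains all lci algebras.

Let $\cM_r$ be the scheme of $\mathbb{G}_m$-equivariant morphisms $\Aff^{r+1}\to\cU$, so that $\cM_0=\cU$. A point of $\cM_r$ consists of a matrix $q$ and linear maps $b\colon\CC^{r+1}\to\CC^n$, $c\colon\CC^{r+1}\to W$, with $\operatorname{Im}c\subseteq\cC_q$. It determines a graded ring which is free over the coordinate ring of $\Aff^{r+1}$, hence an arithmetically Gorenstein subscheme $V\subseteq\PP^{n+r}$ of dimension $r$ and degree $m$. We identify the point with $V$. The conditions defining $\cM_r$ are open under graded flat deformations of the ring. In particular, each irreducible component is preserved locally by projective transformations near the identity.

For $r\ge1$, call $V$ \textsl{admissible} if it maps $\Aff^{r+1}-\{0\}$ into $\cU^\circ$. The pullback of the tangent bundle of $\cU^\circ$ is then a vector bundle $\cT_V$ on $\PP^r$, equal to the direct image of $N_V$. Since $\cU$ is affine, a deformation of the map on $\Aff^{r+1}-\{0\}$ extends uniquely across $0$. Hence $\cM_r$ has tangent space $H^0(\cT_V)$ and obstruction space $H^1(\cT_V)$ at $V$.

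\subsection{Linkage vector fields}
The algebra $\Tor_\bullet^{O[x]}(A,A)$ is the Koszul homology of $A\otimes_OA$ with respect to the elements $x_i\otimes1-1\otimes x_i$. We have $\Tor_1=I/I^2$. The module $\Tor_n$ is the annihilator of these elements, which is $\Hom_A(\Hom_O(A,O),A)$; evaluation on $\lambda$ identifies it with $A(-n-2)$. The product is therefore a map
\begin{equation}\label{product}
\textstyle\bigwedge^n(I/I^2)\to A(-n-2).
\end{equation}
It commutes with base change. Over the lci locus it is an isomorphism, because there $\Tor_\bullet$ is the exterior algebra on $\Tor_1$.

Let $\mathbf{V}\subseteq I$ be the $\CC$-span of the relations expressing the $x_ix_j$ in the basis. These have degree $2$. By \eqref{product}, each $v\in\bigwedge^{n-1}\mathbf{V}$ defines a vector field $\theta_v$ on $\cU$ of degree $2(n-1)-(n+2)=m-6$. We call $\theta_v$, $x_i\theta_v$ and $x_1^2\theta_v$ the \textsl{linkage fields}.

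\begin{lemma}\label{tangent}
The linkage fields preserve the ideal of $\Sigma$.
\end{lemma}
\begin{proof}
Since $\Sigma$ is smooth, it suffices to check tangency at each point. The image of $\bigwedge^{n-1}(I/I^2)$ in $\Hom(I,A)$ is invariant under translations, so we may take the point to be some $A_q$. There the image lies in degrees $\ge m-6\ge0$. But $\Hom(I_q,A_q)$ vanishes in positive degrees, and its part of degree $0$ is the tangent space to $\cU_0$.
\end{proof}

The next result is the main use of the bound $m\le7$.

\begin{proposition}\label{span}
Let $\Gamma$ be a point of $\cM_1$ over a field $K\supseteq\CC$, and suppose that the curve $\Gamma$ is lci. Let $u_1,u_2$ be the coordinates on $\Aff^2$.
\begin{enumerate}
\item[\rm(i)] $H^1(N_\Gamma(\nu))=0$ for $\nu\ge0$.
\item[\rm(ii)] For $\nu\ge1$, every element of $H^0(N_\Gamma(\nu))$ is a $K[u_1,u_2]$-linear combination of pullbacks of linkage fields.
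\end{enumerate}
\end{proposition}
\begin{proof}
Let $R$ be the coordinate ring of $\Gamma$ and $\cI$ its ideal sheaf. Put $\cJ=\cI(2)$ and $\cW=N_\Gamma^*(2)$. Let $F_\bullet\to\cJ$ be the sheafification of \eqref{res}; note that $\mathbf{V}\otimes K$ maps isomorphically to $V_0$. Since $R$ is Gorenstein and $\omega_\Gamma\cong\cO_\Gamma$,
$$H^2(\cI(j))=(R_{-j})^*,\qquad H^p(\cI(j))=0\quad\text{for }p=1\text{ and }3\le p\le n.$$
The higher homology sheaves of $F_\bullet\otimes\cJ(e)$ are supported on a curve. Hence
$$\mathbb{H}^p(F_\bullet\otimes\cJ(e))\to H^p(\cJ^{\otimes2}(e))$$
is surjective for $p\ge0$. We compute the source from the spectral sequence with $E_1^{-i,p}=H^p(F_i\otimes\cJ(e))$.

For $e=-1$, the only nonzero term of total degree $1$ is $E_1^{-1,2}=V_1$. The differential $V_2\otimes R_1^*\to V_1$ is surjective by \eqref{inj}. Thus $H^1(\cJ^{\otimes2}(-1))=0$.

For $e\ge0$, the only term of total degree $0$ besides $E_1^{0,0}$ is $V_2\otimes(R_{-e})^*$. It vanishes for $e\ge1$. For $e=0$ and $n=5$, it is killed by $V_3\otimes R_1^*\to V_2$. Since $H^0(\cJ(e))=V_0\cdot\mathbb{S}_e$, the map $V_0^{\otimes2}\otimes\mathbb{S}_e\to H^0(\cJ^{\otimes2}(e))$ is surjective for $e\ge7-m$.

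The sheaf $\bigwedge^2\cJ$ is a direct summand of $\cJ^{\otimes2}$. It is annihilated by $\cI$, and so equals $\bigwedge^2\cW$. We have proved the case $k=2$ of the statement
\begin{equation}\label{wedge}
\textstyle H^1((\bigwedge^k\cW)(-1))=0,\qquad\bigwedge^kV_0\otimes R_e\twoheadrightarrow H^0((\bigwedge^k\cW)(e))\quad\text{for }e\ge7-m.
\end{equation}
Assume it for $k$, and put $\mathcal{F}=\bigwedge^k\cW$. The kernel of the surjection $V_0\otimes\mathcal{F}\to\cW\otimes\mathcal{F}$ is a quotient of $V_1\otimes\mathcal{F}(-1)$. As $H^1$ is right exact on a curve, $H^1(\cW\otimes\mathcal{F}(-1))=0$, and $V_0\otimes H^0(\mathcal{F}(e))$ maps onto $H^0(\cW\otimes\mathcal{F}(e))$ for $e\ge0$. Passing to the summand $\bigwedge^{k+1}\cW$ gives \eqref{wedge} for $k+1$.

Finally, \eqref{product} identifies $\bigwedge^{n-1}\cW$ with $N_\Gamma(m-6)$ and takes $v$ to $\theta_v$. Both assertions follow from \eqref{wedge} with $k=n-1$.
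\end{proof}

\subsection{A normal form}\label{normalform}
Choose generators $\ell,u_1,u_2,x_1,\dots,x_n$ of the maximal ideal of $X$ generically. Put $B=\CC[[\ell]]$ and $P=B[[u_1,u_2]]$. By Theorem~\ref{structure}(ii), the completion $\widehat\cO_X$ is a free $P$-module with basis $1,x_1,\dots,x_n,x_1^2$. It is classified by a homomorphism $\phi\colon O\to P$. For $f\in O_w$, the reduction of $\phi(f)$ modulo $\ell$ has order at least $w$. Its part of degree $w$ is $\phi_0(f)$, where $\phi_0\colon O\to\CC[u_1,u_2]$ is the point $\Gamma_0\in\cM_1$.

Grade $G=O[u_1,u_2,\ell]$ by the weight on $O$, together with $\deg u_i=1$ and $\deg\ell=5$. Let $\hG$ be its completion along the ideal of elements of positive degree. Then $\phi$ extends to a continuous homomorphism of $P$-algebras $\hG\to P$.

\begin{proposition}\label{straight}
There is a continuous $P$-algebra automorphism $g$ of $\hG$, preserving the inverse images of $\Sigma$ and of $\cU^\circ$ in $\Spec\hG$, such that $\psi=\phi\circ g$ has the following property. For every $f\in O_w$, the element $\psi(f)$ is a polynomial in $B[u_1,u_2]$ of degree at most $w$, and $\psi(f)\equiv\phi_0(f)\bmod\ell$.
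\end{proposition}
\begin{proof}
Since $O$ is generated in weights less than $\deg\ell$, we can write $\phi=\sum_{d\ge0}\phi_d$, where $\phi_d$ raises degrees by $d$ and $\phi_0$ is as above. Suppose that, for all $d'<d$ and all $f\in O_w$, the polynomial $\phi_{d'}(f)$ has degree at most $w$ in $u$. Let $\epsilon(f)$ be the sum of the terms of $\phi_d(f)$ of degree greater than $w$ in $u$. The identity $\phi_d(ff')=\sum_j\phi_j(f)\phi_{d-j}(f')$ gives
$$\epsilon(ff')=\phi_0(f)\epsilon(f')+\phi_0(f')\epsilon(f).$$
Hence $\epsilon=\sum_a\ell^a\epsilon_a$, where $\epsilon_a$ is a derivation along $\phi_0$ of degree $d-5a\ge1$, that is, an element of $H^0(N_{\Gamma_0}(d-5a))$.

By Proposition~\ref{span}(ii), there is a $\CC[u,\ell]$-linear combination $D_d$ of linkage fields, homogeneous of degree $d$, with $\phi_0\circ D_d=\epsilon$. Replacing $\phi$ by $\phi\circ\exp(-D_d)$ leaves $\phi_{d'}$ unchanged for $d'<d$ and replaces $\phi_d$ by $\phi_d-\epsilon$. Continuing in this way, we obtain a convergent product $g$ of automorphisms. A monomial of degree greater than $w$ which has degree at most $w$ in $u$ is divisible by $\ell$, so $\psi$ has the stated form.

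By Lemma~\ref{tangent}, $g$ preserves the inverse image of $\Sigma$. The morphism $\Spec\hG\to\cU$ is regular, so the inverse image of the smooth locus of $\cU$ is the regular locus of $\hG$. This is preserved by every automorphism.
\end{proof}

\section{Results from surface theory}\label{geometry}

\subsection{The dimension of the space of surfaces}
Let $u_0,u_1,u_2$ be coordinates on $\Aff^3$. Setting $u_0=0$ defines a morphism $\cM_2\to\cM_1$.

\begin{proposition}\label{dimension}
Let $E$ be an admissible point of $\cM_2$ over a field $K\supseteq\CC$, such that $\Gamma=E\cap\{u_0=0\}$ is lci. Then $\cM_2$ is smooth of dimension $m^2+10$ at $E$, and $\cM_1$ is smooth of dimension $m^2$ at $\Gamma$.
\end{proposition}
\begin{proof}
The second assertion follows from Proposition~\ref{span}(i), since $\chi(N_\Gamma)=\deg N_\Gamma=m^2$.

For the first, consider $0\to\cT_E(\nu-1)\to\cT_E(\nu)\to\cT_\Gamma(\nu)\to0$ with $\nu\ge1$. The linkage fields are defined on all of $\cU$, so $H^0(\cT_E(\nu))\to H^0(\cT_\Gamma(\nu))$ is surjective by Proposition~\ref{span}(ii). Also $H^1(\cT_\Gamma(\nu))=0$. Thus $H^p(\cT_E(\nu-1))\to H^p(\cT_E(\nu))$ is injective for $p=1,2$. By Serre vanishing, $H^1(\cT_E)=H^2(\cT_E)=0$. It remains to compute $\chi(\cT_E)$.

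Let $\mathcal{P}=\cU^\circ/\mathbb{G}_m$, let $\eta=c_1(\cO_{\mathcal{P}}(1))$, and let $p\colon\mathcal{Z}\to\mathcal{P}$ be the universal finite scheme. Then
$$p_*\cO_{\mathcal{Z}}=\cO\oplus\cO(-1)^n\oplus\cO(-2),\qquad\omega_p=p^*\cO(2).$$
The bundle $\cT_E$ is the pullback of a bundle $\cT$ on $\mathcal{P}$. Put $\tau=[p_*\cO_{\mathcal{Z}}(1)^n]-[\cT]$. Over the lci locus, $\tau=p_*T_p$, where the virtual tangent bundle $T_p$ has rank $0$ and $c_1(T_p)=-2p^*\eta$. Apply Riemann-Roch for lci morphisms \cite[Corollary 18.3.1]{Fulton}, first to $\cO_{\mathcal{Z}}$ and then to $T_p$. This gives
$$p_*c_2(T_p)=(2m+12)\eta^2,\qquad\ch(\tau)=-2m\eta+(2m-12)\eta^2+\cdots.$$

The complement of the lci locus has codimension at least $3$. Indeed, $\cU$ is irreducible of dimension $mn$, and there are finitely many isomorphism classes of Gorenstein algebras of length at most $7$ \cite{CN}. The locus of a given algebra has codimension equal to the dimension of its automorphism group. A Gorenstein algebra which is not lci has a local factor of embedding dimension at least $3$, and hence three independent derivations with values in the socle.

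The formula for $\ch(\tau)$ therefore holds on all of $\mathcal{P}$ in degrees at most $2$. The pullback of $\tau$ to $\PP^2$ has Euler characteristic $-3m+(2m-12)$, and so $\chi(\cT_E)=n(m+1)+m+12=m^2+10$.
\end{proof}

\subsection{Nonreduced elliptic cycles}
The following estimate will be used to rule out nonreduced surfaces.

\begin{lemma}\label{cycle}
Let $Z=\sum_{i=1}^sz_iC_i$ be a compact effective divisor on a smooth surface, with canonical class $K$. Suppose that $d_i=K\cdot C_i=-Z\cdot C_i\ge0$ for all $i$, that $-Z^2=m$, and that $\chi(\cO_D)\ge1$ for $0<D<Z$. If $\delta=\sum(z_i-1)d_i$ is positive, then $2s\ge3\delta+5$.
\end{lemma}
\begin{proof}
For $0<D<Z$ we have $2\chi(\cO_D)=D\cdot(Z-D)$, so $Z$ is connected and its intersection matrix is negative definite. Since $Z$ is not reduced, its support has arithmetic genus $0$. It is thus a tree of smooth rational curves meeting transversally, and $C_i^2=-2-d_i$. Put
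$$a=\sum\lfloor z_i/2\rfloor d_i,\qquad b=\sum\lfloor(z_i-1)/2\rfloor d_i.$$
Then $a+b=\delta$, and $b\le a\le3$ because $\sum z_id_i=m\le7$.

Write $Z=2D+\xi$ with $\xi$ reduced, and let $k$ be the number of connected components of $\xi$. From $8\chi(\cO_D)=Z^2-\xi^2$ we get $-\xi^2\ge8+m$. Since $K\cdot\xi=m-2a$,
$$k=\chi(\cO_\xi)=-\tfrac12(\xi^2+K\cdot\xi)\ge4+a.$$
Let $e$ be the number of even $z_i$, so that $s\ge4+a+e$. If $b=0$, then $e\ge1$ and $2s\ge10+2\delta$, which suffices because $\delta\le3$.

Suppose that $b\ge1$, so that some $z_j\ge3$. Let $z_i$ be even and let $v_i$ be the valence of $C_i$ in the tree. The sum of $2C_i$ and the neighbors of $C_i$ is a proper subcycle of $Z$, with Euler characteristic $4+d_i-v_i$. Hence
\begin{equation}\label{valence}
v_i\le3+d_i\quad\text{if $z_i$ is even.}
\end{equation}
Deleting these vertices from the tree leaves $k$ components. Therefore
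$$4+a\le k\le1+\sum_{z_i\text{ even}}(2+d_i)=1+2e+a-b,$$
that is, $2e\ge3+b$. If $b=1$, then $2s\ge12+2a\ge3a+8$. If $b=2$, then $e\ge3$ and $2s\ge14+2a\ge3a+11$. These are the required inequalities.

If $b=3$, then one curve $C$ has $z=7$ and $d=1$, and all the others are $(-2)$-curves. Here $\delta=6$, and we must exclude $s\le11$. Each branch of the tree at $C$ is a Dynkin diagram, attached at a single vertex $j$. Its multiplicities are $7$ times the $j$th column of the inverse Cartan matrix. Since $Z\cdot C=-1$, the multiplicities $z_j$ of the attaching vertices add up to $20$. This is not divisible by $7$, so some branch has determinant divisible by $7$. If $s\le11$, that branch is $A_6$, and it contributes $j(7-j)\le12$. So there is another branch, with at most $4$ vertices. Its determinant is prime to $7$, so the relevant column of its inverse Cartan matrix is integral. In rank at most $4$ this happens only for the central vertex of $D_4$. That vertex would have multiplicity $14$ and valence $4$, contrary to \eqref{valence}.
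\end{proof}

\subsection{Limits of del Pezzo surfaces}
We can now identify the components of $\cM_2$ which arise from $X$.

\begin{theorem}\label{delpezzo}
Let $\cN$ be an irreducible component of $\cM_2$ of dimension $m^2+10$. Suppose that $\cN$ contains a surface whose section $u_0=0$ is $\Gamma_0$. Then the general member of $\cN$ is a smooth del Pezzo surface of degree $m$.
\end{theorem}

We divide the proof into two lemmas.

\begin{lemma}\label{reduced}
The general member of $\cN$ is reduced and has at most two irreducible components.
\end{lemma}
\begin{proof}
The component $\cN$ is invariant under $GL_3$. Let $\cN_1\subseteq\cM_1$ and $\cN_0\subseteq\cM_0$ be the closures of its images under restriction to subspaces of $\Aff^3$. Then $\Gamma_0\in\cN_1$, so the general member $\Xi$ of $\cN_0$ is curvilinear. Let $m-\delta$ be its number of points, and write $\dim\cN_1=m^2-h$.

We claim first that
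\begin{equation}\label{sweep}
2h\le4+\delta.
\end{equation}
The stabilizer of $\Xi$ in $PGL_{n+1}$ embeds in $\Aut\Xi$, which has dimension $\delta$. For if a projective transformation induces the identity on $\Xi$, then it acts on the linear forms $\langle1,x_1,\dots,x_n\rangle=\ker\lambda$ as multiplication by a unit of $\cO_\Xi$. Since $\lambda$ generates the dual module, a unit which preserves $\ker\lambda$ is constant. As $\cN_0$ contains an open subset of the orbit of $\Xi$, we find $\dim\cN_0\ge m^2-2m-\delta$.

By Lemma~\ref{linear}, a point of $\cM_2$ is determined by its restrictions to two distinct planes in $\Aff^3$. So $\cN$ embeds in $\cN_1\times_{\cN_0}\cN_1$ and dominates $\cN_0$. Thus
$$m^2+10\le2\dim\cN_1-\dim\cN_0\le m^2+2m-2h+\delta,$$
which implies \eqref{sweep}.

To bound $h$ from below, we deform $\widetilde S$. By \cite{Laufer80}, a strictly pseudoconvex neighborhood of $Z$ has a deformation $\{\widetilde S_t\}$ over a smooth germ $Q$ such that $T_tQ\to H^1(T_{\widetilde S_t})$ is surjective for all small $t$. We have $h^0(\cO_Z(Z))=0$ and $h^1(\cO_Z(Z))=m$. Hence the germ at $Z$ of the relative Douady space is a subgerm $Q'\subseteq Q$ of codimension at most $m$. It carries a family of divisors $Z_t$; put $L_t=\cO_{Z_t}(-Z_t)$.

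By Theorem~\ref{structure}(ii), the sections $u_i,x_i$ of $L$ extend to $L_t$. For small $t$, the $\CC[u_1,u_2]$-module $\bigoplus H^0(L_t^j)$ is free on $1,x_1,\dots,x_n,x_1^2$ in degrees $j\le6$. These degrees contain the multiplication table and its associativity relations. We obtain a morphism $Q'\to\cM_1$, $t\mapsto\Gamma_t$. Since $\cM_1$ is smooth of dimension $m^2$ at $\Gamma_0$, the inverse image of $\cN_1$ has an irreducible component $Q''\ni0$ of codimension at most $m+h$ in $Q$.

Let $t\in Q''$ be general and write $Z_t=\sum_{i=1}^sz_iC_i$. Subcycles of $Z_t$ specialize to subcycles of $Z$ with the same intersection numbers. So $Z_t$ satisfies the hypotheses in the first two sentences of Lemma~\ref{cycle}. Define $d_i$ as there, and put $\delta_t=\sum(z_i-1)d_i=m-\sum d_i$. Let $u$ be a general linear combination of $u_1,u_2$. Since $H^1(L_t)=0$, the natural map $Z_t\to\Gamma_t$ is an isomorphism on the subschemes $u=0$. Thus $\Gamma_t\cap\{u=0\}$ has $m-\delta_t$ points. It belongs to $\cN_0$, and therefore $\delta\le\delta_t$.

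Suppose that $Z_t$ is not integral. Then the $C_i$ are smooth rational curves, and $h^1(\cO_{C_i}(C_i))=d_i+1$. As $t$ is general, every $C_i$ deforms along $Q''$. The tangent space to the reduced space $Q''$ at $t$ is therefore killed by
$$T_tQ\to H^1(T_{\widetilde S_t})\to\bigoplus_iH^1(\cO_{C_i}(C_i)).$$
The second map is surjective, because the underlying map of sheaves has finite cokernel and coherent $H^2$ vanishes on $\widetilde S_t$. Hence $\sum(d_i+1)\le m+h$, or $s\le h+\delta_t$. By \eqref{sweep}, $2s\le4+3\delta_t$. Lemma~\ref{cycle} now forces $\delta_t=0$ and $s\le2$. The same conclusion is clear if $Z_t$ is integral.

It follows that the Cohen-Macaulay curve $\Gamma_t$ is reduced, with at most two components. The same is then true of the general member of $\cN_1$, and hence of the general member of $\cN$.
\end{proof}

The nonnormal surfaces in the next lemma belong to Reid's classification \cite{Reid94}. We only need to count parameters.

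\begin{lemma}\label{count}
The members of $\cM_2$ which are reduced, nonnormal, and have at most two components form a family of dimension at most $m^2+m+1$.
\end{lemma}
\begin{proof}
Let $E\subseteq\PP^m$ be such a surface; recall that $\omega_E=\cO_E(-1)$. We use the classification of surfaces of minimal degree. The canonical module of such a surface $V$, of degree $d$, has Hilbert series $((d-1)t^2+t^3)/(1-t)^3$. So a divisor on $V$ whose ideal sheaf is isomorphic to $\omega_V(1)$ has Hilbert series $(1-t^2)/(1-t)^3$, and is a plane conic.

\smallskip\noindent
\emph{The irreducible case.} The surface $E$ is singular along a curve, so its normalization $V$ has sectional genus $0$. Thus $V$ is a rational normal scroll $S(a,m-a)\subseteq\PP^{m+1}$, with $0\le a\le m/2$, and $E$ is its projection from a point $p$. The conductor is a plane conic in $V$. Its ideal lies in the coordinate ring of $E$, so its plane contains $p$. The scroll contains a conic only if $a\le2$, and the planes of the conics then sweep out a locus of dimension $4-a$. Since $\dim\Aut V=m-2a+5$, the surfaces $E$ depend on at most
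$$(m^2+2m)+(4-a)-(m-2a+5)=m^2+m+a-1$$
parameters.

\smallskip\noindent
\emph{The reducible case.} Let $E=E_1\cup E_2$, with degrees $d_1+d_2=m$, and let $\Gamma_1\cup\Gamma_2$ be a general hyperplane section. It has trivial dualizing sheaf, so the ideal of each component is the dualizing sheaf of the other. It follows that each $\Gamma_i$ has genus $0$ and is linearly normal. Hence $E_i$ has minimal degree in its span, and $C=E_1\cap E_2$ is a plane conic. Conics in $\PP^m$ depend on $3m-1$ parameters. It suffices to show that, for fixed $C$, the surface $E_i$ depends on at most $m(d_i-1)+1$ parameters.

The rational normal curves of degree $d_i$ in a hyperplane which contain a given scheme of length two depend on $h^0(N_{\Gamma_i}(-C))=m(d_i-1)$ parameters. If $E_i$ is smooth, then $\cO_{E_i}(-C)=\omega_{E_i}(1)$, and so
$$h^0(N_{E_i}(-C))\le h^0(N_{E_i}\otimes\omega_{E_i})+m(d_i-1).$$
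By the normal bundle and Euler sequences, $H^0(N_{E_i}\otimes\omega_{E_i})$ embeds in the kernel of the cup product with the hyperplane class, $H^1(\Omega^1_{E_i})\to H^2(\omega_{E_i})$. This kernel has dimension at most $1$. If $E_i$ is a cone of degree at least $3$, then $C$ is a sum of two rulings. The vertex lies in the singular locus of $C$, and so depends on at most one parameter; the cone is determined by its vertex and a hyperplane section. Finally, the quadric surfaces containing $C$ depend on $(m-3)+4=m+1$ parameters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{delpezzo}]
Since $m^2+m+1<m^2+10$, the two lemmas show that the general member $E$ of $\cN$ is normal. By \cite{HW}, it is either a cone over an elliptic normal curve or a del Pezzo surface with rational double points. The cones depend on only $m^2+m$ parameters. A del Pezzo surface with rational double points deforms, together with its anticanonical ring, to a smooth one. As $E$ lies on only one component of $\cM_2$, the theorem follows.
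\end{proof}

\section{Results from deformation theory}

\subsection{Local smoothing}\label{localproof}
An \textsl{extension} of $E=(b,q,c)\in\cM_2$ is a four-dimensional linear subspace $\Lambda\subseteq W$ such that $\operatorname{Im}c\subseteq\Lambda\subseteq\cC_q$. The pairs $(E,\Lambda)$ form a closed subset of the product of $\cM_2$ with a Grassmannian.

\begin{lemma}\label{extension}
Let $\cN$ be as in Theorem~\ref{delpezzo}. Every point of the smooth locus of $\cN$, with values in a field $K\supseteq\CC$, has an extension defined over $K$.
\end{lemma}
\begin{proof}
First let $E\in\cN$ be a smooth del Pezzo surface. By \cite{Altmann}, the space $T^1$ of the affine cone over $E$ is concentrated in degree $-1$. The reduced base of the graded semiuniversal deformation is a line if $m=7$, and the union of a plane and a line not contained in it if $m=6$.

A vector $\zeta\in W$ with $\operatorname{Im}c+\CC\zeta\subseteq\cC_q$ defines a graded deformation $(b,q,c+t\zeta)$ of the cone over $\CC[t]$, where $\deg t=1$. Every such deformation arises in this way, up to translating the $x_i$. Its class in $T^1$ is linear in $\zeta$. The trivial first order deformations of degree $-1$ are the translations of the $x_i$ and $u_i$, so this class vanishes exactly when $\zeta\in\operatorname{Im}c$. The set of extensions of $E$ is thus the projectivization of the reduced base. In both cases it has exactly one isolated point.

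The isolated points of the fibers form an open subset of the space of pairs $(E,\Lambda)$. Taking a closure, we obtain a variety $\widetilde\cN$ of such pairs which is proper and birational over $\cN$. By the Lang-Nishimura lemma, a $K$-point of the smooth locus lifts along any proper birational morphism.
\end{proof}

\begin{proposition}\label{drop}
Let $m\in\{6,7\}$. Then there are points of $\Def(X)$, arbitrarily close to the origin, whose fibers have embedding dimension at most $m$ everywhere.
\end{proposition}
\begin{proof}
Keep the notation of \S\ref{normalform}, and let $K=\CC((\ell))$. Since $X$ has an isolated singularity, the fibers of $\Spec\widehat\cO_X\to\Spec P$ over nonclosed points are lci. So $\phi$ maps the punctured spectrum of $P$ into $\cU^\circ$. By Proposition~\ref{straight}, so does $\psi$.

Homogenizing $\psi$ with a variable $u_0$ gives a $B$-point of $\cM_2$. Its special fiber is the cone over $\Gamma_0$; let $E$ be its generic fiber. The curve $E\cap\{u_0=0\}$ is a deformation of $\Gamma_0$, and hence lci.

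We claim that $E$ is admissible. The locus in $\PP^2_B$ which is not mapped to $\cU^\circ/\mathbb{G}_m$ is closed, and it meets the special fiber only at the point $u_1=u_2=0$. By properness, all its points specialize to that one. The completed local ring there is $P$, so the locus is a single closed point. This proves the claim.

By Proposition~\ref{dimension}, $E$ is a smooth point of a component $\cN$ of dimension $m^2+10$. This component contains the special fiber, so it satisfies the hypotheses of Theorem~\ref{delpezzo}. By Lemma~\ref{extension}, $E$ has an extension $\Lambda\subseteq W\otimes K$.

Write $\psi=(b,q,c_0+u_1c_1+u_2c_2)$, with $c_i\in W\otimes B$. Since $E$ is admissible, the $c_i$ span a three-dimensional subspace $\Lambda'\subseteq\Lambda$. The intersections of $\Lambda'$ and $\Lambda$ with $W\otimes B$ are direct summands of ranks $3$ and $4$. Choose $\zeta\in\Lambda\cap(W\otimes B)$ and a $B$-linear form $\mu\colon W\otimes B\to B$ with $\mu(c_i)=0$ and $\mu(\zeta)=1$. Put
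$$\psi_t=(b,\ q,\ c_0+u_1c_1+u_2c_2+t\zeta).$$
Because $\Lambda\subseteq\cC_q$, this is a point of $\cU$ with values in $B[u_1,u_2,t]$. Applying $\mu$ shows that the inverse image of $\Sigma$ is contained in $\{t=0\}$.

Extend $\psi_t$ to a continuous homomorphism $\hG\to P[[t]]$, and put $\phi_t=\psi_t\circ g^{-1}$. It reduces to $\phi$ modulo $t$, and so defines a finite flat cover $\cX$ of $\Spec P[[t]]$ which is a deformation of $\Spec\widehat\cO_X$ over $\CC[[t]]$. Since $g$ preserves $\Sigma$, the fibers of this cover have embedding dimension at most $n-1$ wherever $t\ne0$. There, the module of continuous differentials of $\cX$ over $\CC[[t]]$ is locally generated by $(n-1)+3=m$ elements.

In the semiuniversal family, the locus where the relative differentials require $m+1$ generators is defined by a Fitting ideal, and it is finite over $\Def(X)$. Its image is a closed analytic subgerm. We have found a formal arc in $\Def(X)$ which does not lie in this subgerm, and the proposition follows.
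\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
The singularities of nearby fibers are again isolated, Gorenstein and rational \cite{Elkik}, hence canonical, and their embedding dimension does not exceed that of $X$. If $m\le5$, then $X$ has codimension at most $3$ and is smoothable \cite[6.3]{Wahl81}. If $m=6$ or $7$, then Proposition~\ref{drop} and Theorem~\ref{structure} give nearby fibers whose singularities have multiplicity less than $m$. By induction and openness of versality, $X$ is smoothable. Applying this conclusion to the singularities of each nearby fiber shows that the smooth fibers are dense.
\end{proof}

\subsection{Smoothing Calabi-Yau threefolds}\label{globalproof}
We first compare the deformations of a singularity with those of a crepant resolution. There is no restriction on the multiplicity in this subsection.

\begin{lemma}\label{resolution}
Let $X$ be an affine threefold with $\omega_X\cong\cO_X$ and a single singular point $x$. Let $\pi\colon\hX\to X$ be a crepant resolution, and suppose that there is an effective exceptional divisor $D$ with $-D$ ample. If the smooth fibers are dense in $\Def(X,x)$, then $\dim\Def(X,x)>h^1(\hX;T_{\hX})$.
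\end{lemma}
\begin{proof}
Let $F=\pi^{-1}(x)$. We first show that the deformations of $\hX$ are unobstructed (cf.\ \cite[\S3]{Gross}). As in \cite{Nam94}, \cite{Gross} and \cite{Friedman}, it is enough to lift classes in a single cohomology group of $\Omega^1$.

Let $\hX_k$ be a deformation over $A_k=\CC[t]/(t^{k+1})$. Its relative canonical bundle is trivial, since $H^1(\cO_{\hX})=0$. By the $T^1$ lifting criterion \cite{Kawamata}, it suffices to show that $t^k\colon H^2(T_{\hX})\to H^2(T_{\hX_k/A_k})$ is injective. By duality, this means that
$$H^1_F(\Omega^1_{\hX_k/A_k})\to H^1_F(\Omega^1_{\hX})$$
is surjective. The target is spanned by the classes of the exceptional divisors. On a log resolution this follows from the residue sequence and Steenbrink's vanishing theorem $H^1_F(\Omega^1(\log F))=0$ \cite{Steenbrink}, and it descends to $\hX$ by the trace map. These classes come from $H^1_F(\cO^*_{\hX})$. They lift to $H^1_F(\cO^*_{\hX_k})$ because $H^2_F(\cO_{\hX})$, which is dual to $H^1(\omega_{\hX})$, is zero. This proves the surjectivity.

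The hull $R'$ of the deformation functor of $\hX$ is therefore regular of dimension $h^1(T_{\hX})$. Since $H^1(\cO_{\hX})=0$, deformations of $\hX$ blow down \cite{Wahl76}. This gives a homomorphism $R\to R'$ from the hull $R$ of $(X,x)$. We show that it is finite and that its image in $\Spec R$ contains no smooth fiber. The image is then nowhere dense, and the lemma follows.

Consider an arc $R'\to\CC[[t]]$. Let $\cX$ be the complete local total space of the corresponding deformation of $(X,x)$. After replacing $D$ by a multiple, we may assume that $H^1(\cO(-jD))=0$ and $H^0(\cO(-jD))=J^j$ for all $j\ge1$, where $J$ is an ideal of finite colength. As above, $\cO(-D)$ and its trivialization outside $F$ lift to all the $\hX_k$. Taking sections gives an ideal $\cJ\subseteq\cO_{\cX}$ such that each $\cO_{\cX}/\cJ^j$ is a flat deformation of $\cO_X/J^j$. The blowup $\widehat\cX$ of $\cJ$ induces the $\hX_k$, after completion at $x$. It is thus regular, with trivial canonical bundle. It is a crepant modification of $\cX$ whose exceptional divisors dominate $\Spec\CC[[t]]$. In particular, the generic fiber of $\cX$ is singular.

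Suppose now that the arc maps to the closed point of $\Spec R$, so that $\cO_{\cX}=\widehat\cO_{X,x}[[t]]$. The pullback of $\hX$ is a second regular crepant modification of $\cX$. The exceptional divisors of $\widehat\cX$ have discrepancy zero, and so appear on it. For large $j$, the ideal $\cJ^j$ is defined by orders of vanishing along these divisors. It is therefore extended from $\cO_X$, and so equals $J^j\cO_{\cX}$. Thus all the $\hX_k$ are trivial deformations, and the arc is constant. It follows that the closed fiber of $\Spec R'\to\Spec R$ has dimension zero, so that $R\to R'$ is finite.
\end{proof}

We also need the following result of Gross \cite[Theorems 1.9 and 2.2]{Gross}; see \cite[\S3.2]{Friedman} for this formulation. Let $Y$ be a Calabi-Yau threefold with isolated singularities, and let $r$ be the dimension of the cokernel of $\mathbb{T}^1_Y\to H^0(T^1_Y)$. Then $\Def(Y)$ is universal, and as a set it is cut out by $r$ equations in $H^1(T^0_Y)\times\prod_x\Def(Y,x)$. Consequently
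\begin{equation}\label{lower}
\dim\Def(Y)\ge h^1(T^0_Y)+\sum_x\dim\Def(Y,x)-r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmI}]
The hypotheses pass to nearby fibers, by openness of versality and of $\QQ$-factoriality \cite[12.1.10]{KM92}. Over a dense open subset of $\Def(Y)_{\rm red}$, the base is smooth and the family has a simultaneous resolution. Take any fiber in this subset. By Theorem~\ref{thmNS}, a $\QQ$-factorial terminalization of it is smoothable, and the smoothing blows down \cite[11.4]{KM92}. So there are fibers arbitrarily close to it which have a projective crepant resolution. Replace $Y$ by such a fiber, with resolution $\pi\colon\hY\to Y$ and exceptional set $F$. It suffices to prove that $Y$ is smooth.

Let $j\colon U\to Y$ be the inclusion of the smooth locus. Then $\mathbb{T}^1_Y=H^1(U;T_U)$ and $T^1_Y=R^1j_*T_U$ \cite{Schlessinger}. Moreover $T_{\hY}\cong\Omega^2_{\hY}$, and $\pi_*T_{\hY}=T^0_Y$ by \cite{vSS}.

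Let $\widetilde Y$ be the fiber of the simultaneous resolution. Every tangent vector to $\Def(Y)_{\rm red}$ comes from $H^1(T_{\widetilde Y})$. Contracting with the $3$-form, we see that it lies in the image of $H^1(\Omega^2_{\widetilde Y})\to H^1(\Omega^2_U)$. By pullback and trace, this image does not depend on the resolution. Hence
\begin{equation}\label{upper}
\dim\Def(Y)\le h^1(T_{\hY}).
\end{equation}

Next we claim that $H^0(T^1_Y)$ is the sum of the images of $\mathbb{T}^1_Y$ and of $H^0(R^1\pi_*T_{\hY})$. Compare the exact sequences
\begin{gather*}
H^0(R^1\pi_*T_{\hY})\to H^0(T^1_Y)\xrightarrow{\ \partial\ }H^2_F(T_{\hY})\to H^0(R^2\pi_*T_{\hY}),\\
\mathbb{T}^1_Y\to H^2_F(T_{\hY})\to H^2(T_{\hY}).
\end{gather*}
We must show that each $\partial\xi$ maps to zero in $H^2(T_{\hY})$, or equivalently that it is orthogonal to $H^1(\Omega^1_{\hY})$. Since $H^2(\cO_{\hY})=0$ and $Y$ is $\QQ$-factorial, the latter group is spanned by pullbacks of Cartier divisors and by exceptional divisors. The pullbacks vanish near $F$. The exceptional classes come from $H^1_F(\Omega^1_{\hY})$, so their pairing with $\partial\xi$ factors through $H^0(R^2\pi_*T_{\hY})$, where $\partial\xi$ is zero. This proves the claim.

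Thus $H^0(R^1\pi_*T_{\hY})$ and $H^0(T^1_Y)$ have the same image in $H^2(T^0_Y)$, and this image has dimension $r$. The Leray spectral sequence gives
$$h^1(T_{\hY})=h^1(T^0_Y)+\sum_x\dim(R^1\pi_*T_{\hY})_x-r.$$
Together with \eqref{lower} and \eqref{upper}, this yields
$$\sum_x\dim\Def(Y,x)\le\sum_x\dim(R^1\pi_*T_{\hY})_x.$$
As $Y$ is $\QQ$-factorial, there is an effective exceptional divisor $D$ with $-D$ relatively ample. By Lemma~\ref{resolution}, each term on the left is strictly larger than the corresponding term on the right. Hence $Y$ has no singular points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
By Theorem~\ref{local}, the singularities of $Y$ satisfy the hypothesis of Theorem~\ref{thmI}.
\end{proof}

\end{document}
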